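\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem*}{Theorem}
\newtheorem{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\td}{\tilde\delta}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\title{Newton slopes and moduli of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the dimension of the Newton strata in the moduli space of hyperelliptic curves of genus $g$ in odd characteristic $p$, without assuming that $p$ is large compared to $g$.

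We first show that a family whose first slope is at least $\lambda>0$ has dimension at most $6(g/\sqrt p+\sqrt g)/\sqrt\lambda$. We then obtain bounds that are sublinear in $g$ in each fixed characteristic. In particular, a family of supersingular hyperelliptic curves with generic $a$-number $a$ has dimension $O(g^{2/3}+a^2\log^4g)$, with an absolute implied constant.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an odd prime $p$ and a power $q$ of $p$. To a squarefree polynomial $f\in\F_q[x]$ of degree $2g+1$ one attaches the sums
$$S_r(f):=\sum_{x\in\F_{q^r}}\chi_r(f(x)),$$
where $\chi_r$ is the quadratic character of $\F_{q^r}$. The infimum over $r$ of their $q^r$-adic valuations is the first slope of the Newton polygon of the curve $y^2=f(x)$. It is at most $\frac12$, with equality exactly when the curve is supersingular. We ask how many moduli a family of curves can have when this slope is large.

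For additive characters and Artin--Schreier curves, the degree alone gives strong information. Scholten and Zhu \cite{sz} in characteristic $2$, and Blache \cite{bl} in odd characteristic, found the generic first slope, together with a sparse set of genera in which no such curve is supersingular. These results come from the first nonzero term of a $p$-adic expansion. For hyperelliptic curves in odd characteristic the generic first slope is $0$, and that term only detects the $p$-rank.

Let $\HH_g$, $g\geq2$, be the moduli space of smooth hyperelliptic curves over an algebraically closed field $k$ of characteristic $p$; it has dimension $2g-1$. The supersingular locus in the moduli space of principally polarized abelian varieties has codimension about $g^2/4$ \cite{lo}, so one expects its intersection with $\HH_g$ to be very small. The intersection can have positive dimension in large genus: the curves $y^2=A(x)$, with $A$ separable and additive of degree $p^h$, are supersingular and depend on $h-1$ moduli.

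The known upper bounds are much larger. Oort began the study of this intersection with the case $g=3$ \cite{oo}. Glass and Pries \cite{gp} showed that the $p$-rank $0$ locus of $\HH_g$ is pure of dimension $g-1$. Achter and Pries \cite{ap} showed that for $g\geq3$ none of its components is supersingular, which gives the bound $g-2$. Recently Urbanik and Yang \cite{uy} proved that, for fixed $g\geq16$, the positive dimensional supersingular families in all characteristics are not Zariski dense in the Torelli locus; their method concerns primes that are large in terms of $g$. We know of no earlier bound with a saving proportional to $g$ when $p$ is fixed.

In what follows $T\subset\HH_g$ is an irreducible locally closed subvariety. We view the Newton polygon of its generic curve as a convex function $\nu:[0,2g]\to[0,g]$. Our first result applies to every polygon.

\begin{theorem*}
\label{main1}
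Let $n\geq1$ and $0\leq t\leq 2g$ be integers such that $\nu(t)>n\lceil g/p\rceil$. Then
$$\dim T\leq 2\bigl(t-\nu(t)\bigr)+\frac{2(g-1)}{n}-2 .$$
\end{theorem*}

\begin{corollary*}
\label{cor1}
If the first slope of $\nu$ is at least $\lambda>0$, then
$$\dim T\leq 6\sqrt{\frac{1-\lambda}{\lambda}\,g\left\lceil \frac gp\right\rceil}.$$
In particular, the supersingular locus of $\HH_g$ has dimension at most $6(g/\sqrt p+\sqrt g)$.
\end{corollary*}

Thus these loci have dimension $o(g)$ as soon as $p$ and $g$ both tend to infinity, at whatever relative speed. For the supersingular locus, Theorem \ref{main1} with $n=3$ improves on $g-2$ for every $p\geq19$ and all large $g$.

Our second result gives a power saving for each fixed $p$. Let $a$ be the $a$-number of the generic curve of $T$, that is, the corank of its Cartier operator. Let $b$ be the least integer with $p^{b-1}\geq36g^2$, and set
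$$c:=\frac{b(b-1)}{2}+1=O(\log^2g).$$

\begin{theorem*}
\label{main2}
Let $(t,u)$ be a point of the Newton polygon with integer coordinates, such that $u\geq ac+2$. Then
$$\dim T\leq u(t-u)+\frac{2(g-1)}{u-ac-1}-2 .$$
\end{theorem*}

\begin{corollary*}
\label{cor2}
If $T$ consists of supersingular curves, then
$$\dim T=O\bigl(g^{2/3}+a^2\log^4g\bigr).$$
More generally, if the slopes of $\nu$ are at least $\lambda>0$ and have denominators at most $h$, then $\dim T=O\bigl((g^{2/3}+a^2\log^4g+h^2)/\lambda\bigr)$. The implied constants are absolute.
\end{corollary*}

Recall that the condition $a=1$ defines a dense open subset in the moduli space of supersingular principally polarized abelian varieties \cite{lo}. In every odd characteristic, $\HH_g$ therefore meets this open subset in dimension $O(g^{2/3})$. The bound remains $o(g)$ as long as $a=o(\sqrt g/\log^2g)$. We do not obtain a sublinear bound when $p$ is fixed and the $a$-number is larger than this, and our methods say nothing about the existence of isolated supersingular curves.

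We now outline the proofs. A tangent vector to $T$ is a derivation of its function field, and we extend it to the function field of the curve. If the poles of these extensions lie in a fixed divisor, the degree of that divisor bounds the number of tangent vectors. Good extensions come from an observation of Pirola \cite{pi}, see also \cite{np}: on the total space of a one-parameter family, a regular $2$-form that is invariant under the hyperelliptic involution must vanish. The idea of supporting a deformation on the base locus of a space of flat forms is also familiar over the complex numbers \cite{gst}.

In characteristic $0$, Pirola deduces that hyperelliptic curves in an abelian variety are rigid up to translation. De Jong and Oort \cite{djo} studied this statement in characteristic $p$. It fails in the supersingular case, since supersingular Kummer surfaces are unirational \cite{sh}.

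For Theorem \ref{main1} we count the poles instead of excluding them. The Newton polygon provides a horizontal subspace of de Rham cohomology containing many holomorphic forms, and each pole is a zero of high order of a Wronskian of these forms.

For Theorem \ref{main2} we prove a finite-level substitute for rigidity, which applies to supersingular abelian varieties. If there are enough forms in the image of a high power of the Cartier operator, Pirola's argument can be repeated through $b$ purely inseparable descents. A plane curve of degree $O(g)$ has singularities too small to absorb so many descents. The remaining tangent vectors then come from moving a cover of $\PP^1$ of small degree.

Section \ref{sec1} contains the facts that we need about derivations and Newton polygons. The Wronskian bound is proved in Section \ref{sec2}, and the descent is carried out in Section \ref{sec3}. We deduce the results above in Section \ref{sec4}.

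\section{Derivations and Newton polygons}
\label{sec1}

\subsection{Families and their derivations}

\begin{definition}
A \emph{family} over $k$ is a curve $C: y^2=\prod_{i=1}^{2g+2}(x-e_i)$ over a field $K$, where the $e_i$ are distinct, $e_1,e_2,e_3$ lie in $k$, and $K$ is a separable closure of $k(e_1,\ldots,e_{2g+2})$. Its \emph{dimension} is the transcendence degree of $K/k$.
\end{definition}

Ordering the branch points, we see that the generic curve of $T$ gives a family of dimension $\dim T$. Since $k$ is perfect, the dimension of a family equals $\dim_K\Der_k(K)$.

Let $k'\subset\Kb$ be an algebraically closed extension of $k$, of transcendence degree $e$. The separable closure $K'$ of $k'(e_1,\ldots,e_{2g+2})$ contains $K$, and $C_{K'}$ is a family over $k'$ whose dimension is smaller by $e$. We call this operation \emph{enlarging the constants}.

We write $F=K(C)$, and $\iota$ for the hyperelliptic involution. A \emph{lift} of $\delta\in\Der_k(K)$ is a derivation $\td$ of $F$ that extends $\delta$ and commutes with $\iota$. It is determined by $\xi:=\td x$, which can be any element of $K(x)$.

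For a closed point $s$ of $\PP^1_K$ with uniformizer $\pi_s$, let $m_s(\td)$ be the least $m\geq0$ such that $\pi_s^m\td$ preserves the local ring $\OO_s$ and, if $s$ is a branch point, its maximal ideal. For $s\neq\infty$ we can make this explicit. Let $\delta_s$ be the lift with $\delta_sx=\delta e_i$ if $s=e_i$, and with $\delta_sx=0$ otherwise. It is regular on $C$ above $s$. Writing $\td=\delta_s+\eta\,d/dx$, we have
\begin{equation}
\label{poles}
m_s(\td)=\begin{cases}\max(0,1-v_s(\eta))&\text{if $s$ is a branch point,}\\ \max(0,-v_s(\eta))&\text{otherwise.}\end{cases}
\end{equation}
Thus $\td$ is regular on $C$ above $s$ if and only if $m_s(\td)=0$. At a branch point with $m=m_s(\td)\geq1$, it has a pole of order $2m-1$ on $C$.

\begin{lemma}
\label{count}
Let $\Xi\subset\Der_k(K)$ be a subspace, $\delta\mapsto\td$ a $K$-linear choice of lifts on $\Xi$, and $R=\sum r_s\,s$ an effective divisor on $\PP^1_K$. If $m_s(\td)\leq r_s$ for all $s$ and all $\delta\in\Xi$, then $\dim\Xi\leq\deg R$.
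\end{lemma}

\begin{proof}
Taking polar parts in the sense of (\ref{poles}) gives a linear map from $\Xi$ to a space of dimension $\deg R$. If $\delta$ is in the kernel, then $\xi$ is a polynomial of degree at most $2$, and $\xi(e_i)=\delta e_i$ for all $i$. As $\delta e_1=\delta e_2=\delta e_3=0$, we get $\xi=0$, and then $\delta=0$.
\end{proof}

Note that the integers $m_s$ and the statement of the lemma do not depend on the coordinate on $\PP^1_K$.

\subsection{Subobjects given by the Newton polygon}

Let $J$ be the Jacobian of $C$ and $X=J[p^\infty]$. We use the following facts from \cite{zi} and \cite[\S1]{oz}. Over any field of characteristic $p$, a $p$-divisible group has a filtration with isoclinic graded pieces, in which the smaller slopes occur as quotients; here the slope is the ratio of the dimension to the height. Over a separably closed field, an isoclinic group is isogenous to a power of a simple group defined over $\F_p$.

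\begin{lemma}
\label{quotient}
If $(t,u)$ is an integral point of the Newton polygon, then $X$ has a quotient $p$-divisible group over $K$ of height $t$ and dimension $u$.
\end{lemma}

\begin{proof}
By the facts above, the slope filtration can be refined to a filtration with simple graded pieces. The heights and dimensions of the corresponding quotients of $X$ are the integral points of the polygon.
\end{proof}

Set $H=H^1_{\rm dR}(C/K)$, with its Gauss--Manin connection $\nabla$, and let $\omega=H^0(C,\Omega^1_{C/K})\subset H$. The next lemma holds at every integer abscissa, whatever the denominators of the slopes.

\begin{lemma}
\label{horizontal}
For every integer $0\leq t\leq2g$ there is a $\nabla$-stable subspace $H'\subset H$ of dimension $t$ such that $\dim(H'\cap\omega)\geq\nu(t)$.
\end{lemma}

\begin{proof}
Choose a Cohen ring of $K$ with a Frobenius lift $\sigma$, and let $M$ be the value on this ring of the contravariant Dieudonn\'e crystal of $X$ \cite{bbm}. It has a connection, and horizontal maps $\mathsf F:\sigma^*M\to M$ and $\mathsf V:M\to\sigma^*M$ whose composites are $p$. We have $M/pM=H$, and the kernel of $\mathsf F$ modulo $p$ is $\sigma^*\omega$.

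The slope filtration gives a $\nabla$-stable filtration of $M[1/p]$ whose graded pieces have horizontal bases. Hence $M$ has a $\nabla$-stable saturated submodule $M_0$ of rank $t$. Define $M_{i+1}$ as the saturation of $\mathsf F(\sigma^*M_i)$ in $M$; it is again $\nabla$-stable of rank $t$.

Since $\sigma^*M_i$ is saturated, $\mathsf V$ maps $M_{i+1}$ into it. So the cokernel of $\mathsf F:\sigma^*M_i\to M_{i+1}$ is killed by $p$, and its length is
$$\ell_i=\dim\bigl((M_i/pM_i)\cap\omega\bigr).$$
The sum $\ell_0+\cdots+\ell_{n-1}$ is the exponent of the largest power of $p$ dividing the image under $\wedge^t\mathsf F^n$ of a generator of $\wedge^tM_0$. All slopes of $\wedge^tM$ are at least $\nu(t)$, so this sum is at least $n\nu(t)-O(1)$ as $n\to\infty$. Therefore $\max_i\ell_i\geq\nu(t)$, and we take $H'=M_i/pM_i$ for an index $i$ attaining the maximum.
\end{proof}

\section{Wronskians, and the poles of the lifts}
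\label{sec2}

In this section we prove the following bound.

\begin{proposition}
\label{wronskian}
Consider a family of dimension $d$ and a $\nabla$-stable subspace $H'\subset H$ of dimension $t$. Set $W=H'\cap\omega$ and $u=\dim W$. If $r\geq2$ is an integer with $u>(r-1)\lceil g/p\rceil$, then
$$d\leq2(t-u)+\frac{2(g-r)}{r-1}.$$
\end{proposition}

\subsection{Lifts preserving a space of forms}

Let $Q$ be the base divisor of $W$ on $C$. As $K$ is infinite, we can choose nonzero forms $v_1,v_2\in W$ whose divisor of common zeros is $Q$.

The connection induces a $K$-bilinear map $(\delta,v)\mapsto\theta_\delta(v)$ from $\Der_k(K)\times\omega$ to $H/\omega=H^1(C,\OO_C)$. For $v\in W$ its values lie in $H'/W$. Hence the subspace
$$\Xi:=\{\delta:\ \theta_\delta(v_1)=\theta_\delta(v_2)=0\}$$
satisfies
\begin{equation}
\label{codim}
\dim\Xi\geq d-2(t-u).
\end{equation}

\begin{lemma}
\label{lift}
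Each $\delta\in\Xi$ has a unique lift $\td$ whose poles on $C$ are bounded by $Q$. It depends linearly on $\delta$, and the Lie derivative $\LL_{\td}$ preserves $W$.
\end{lemma}

\begin{proof}
Cover $C$ by $\iota$-stable affine open sets $U_i$, with regular lifts $\delta_i$ on $U_i$. For $v\in\omega$, the class $\nabla_\delta v$ is represented in the \v Cech--de Rham complex by the forms $\LL_{\delta_i}v$ and the functions $v(\delta_i-\delta_j)$ \cite{ko}.

For $l=1,2$, the vanishing of $\theta_\delta(v_l)$ gives regular functions $h_{l,i}$ on $U_i$ with $v_l(\delta_i-\delta_j)=h_{l,i}-h_{l,j}$. As $p$ is odd, we may take them anti-invariant under $\iota$. The derivations $\delta_i-h_{l,i}/v_l$ then glue to a lift $\td_l$ with poles bounded by the divisor of $v_l$.

Multiplying the relative vector field $\td_2-\td_1$ by $v_1v_2$, we get a form equal to $h_{1,i}v_2-h_{2,i}v_1$ on $U_i$. It is holomorphic and $\iota$-invariant, hence zero. So $\td:=\td_1=\td_2$ has poles bounded by $Q$. If two such lifts differ by $\zeta$, then $v_1(\zeta)$ is a regular anti-invariant function, and $\zeta=0$. This gives uniqueness, and linearity follows.

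Let $v\in W$. The functions $h_i=v(\delta_i-\td)$ are regular on $U_i$, and $\LL_{\delta_i}v-\LL_{\td}v=dh_i$. Thus $\LL_{\td}v$ is holomorphic and represents $\nabla_\delta v$. It therefore lies in $H'\cap\omega=W$.
\end{proof}

\subsection{The Wronskian}

We change the coordinate $x$ over $K$ so that $\infty$ is not a branch point and does not lie under $Q$. We identify a form $A(x)\,dx/y$ with the polynomial $A$, of degree at most $g-1$. Let $\mathbf w$ be the column vector formed by a basis of $W$, and set
$$\Delta:=\mathbf w\wedge\mathbf w'\wedge\cdots\wedge\mathbf w^{(r-1)},$$
the derivatives being taken with respect to $x$. The coordinates of $\Delta$ are Wronskians; we denote by $v_s(\Delta)$ the minimum of their valuations at a finite point $s$.

\begin{lemma}
\label{degree}
We have $r\leq p$, $\Delta\neq0$, and $\sum_{s\neq\infty}v_s(\Delta)\deg s\leq r(g-r)$.
\end{lemma}

\begin{proof}
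The nonzero elements of $W$ have $u$ distinct degrees, and at most $\lceil g/p\rceil$ of these lie in any class modulo $p$. So $W$ contains $r$ monic polynomials whose degrees $d_1,\ldots,d_r$ are distinct modulo $p$. Their Wronskian has leading coefficient $\prod_{i<j}(d_j-d_i)\neq0$, and degree $\sum d_i-\binom r2\leq r(g-r)$. It is a $K$-linear combination of the coordinates of $\Delta$.
\end{proof}

\begin{lemma}
\label{local}
For $\delta\in\Xi$ and every finite closed point $s$, we have $v_s(\Delta)\geq\binom r2\,m_s(\td)$.
\end{lemma}

\begin{proof}
Write $\td=\delta_s+\eta\,d/dx$ as in (\ref{poles}), and $m=m_s(\td)$; we may assume $m\geq1$. On polynomials, the Lie derivative is given by
\begin{equation}
\label{lie}
\LL_{\td}A=\delta_sA+\eta A'+\gamma A,\qquad \gamma=\eta'-\frac12\sum_{i}\frac{\xi-\delta e_i}{x-e_i}.
\end{equation}
By Lemma \ref{lift}, there is a matrix $B$ with entries in $K$ such that $\LL_{\td}\mathbf w=B\mathbf w$. The operator $E=\delta_s-B$ preserves $\OO_s^u$ and commutes with $d/dx$.

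If $s=e_i$, let $j$ be the least valuation at $s$ of an element of $W$, and put $\mathbf z=(x-e_i)^{-j}\mathbf w$. Otherwise put $j=0$ and $\mathbf z=\mathbf w$. In both cases $\mathbf z\in\OO_s^u$, and by (\ref{lie}) the vector $E\mathbf z+\eta\mathbf z'$ is a $K(x)$-multiple of $\mathbf z$. By induction,
$$E^n\mathbf z\equiv(-\eta)^n\mathbf z^{(n)}\quad\text{modulo}\quad K(x)\mathbf z+\cdots+K(x)\mathbf z^{(n-1)}.$$
It follows that
$$\mathbf z\wedge E\mathbf z\wedge\cdots\wedge E^{r-1}\mathbf z=(-\eta)^{\binom r2}\,\mathbf z\wedge\mathbf z'\wedge\cdots\wedge\mathbf z^{(r-1)}.$$
The left side is regular at $s$, so that
\begin{equation}
\label{val}
v_s(\Delta)\geq jr-\binom r2v_s(\eta).
\end{equation}
This proves the lemma when $s$ is not a branch point.

Suppose $s=e_i$, so that $v_s(\eta)=1-m$. The divisor $Q$ has multiplicity $2j$ above $s$; thus $2m-1\leq2j$, and $m\leq j$. Choose $A\in W$ of valuation $j$. By (\ref{lie}), the coefficient of $(x-e_i)^{j-m}$ in $\LL_{\td}A$ is the product of $j-m+\frac12$ and a nonzero constant. This coefficient vanishes, because $\LL_{\td}A\in W$. Hence $j-m\geq\frac{p-1}2$. As $r\leq p$, we get $jr\geq\binom r2$, and (\ref{val}) gives the result.
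\end{proof}

\begin{proof}[Proof of Proposition \ref{wronskian}]
The lifts of Lemma \ref{lift} are regular above $\infty$. Lemmas \ref{count}, \ref{degree} and \ref{local} give $\dim\Xi\leq r(g-r)/\binom r2=2(g-r)/(r-1)$. We conclude with (\ref{codim}).
\end{proof}

\section{Descent along the Cartier operator}
\label{sec3}

We keep the integers $b$ and $c$ of the introduction, and set $N=b+1$ and $c_j=j(j-1)/2$, so that $c=c_b+1$. We write $\Car$ for the Cartier operator, and $\Omega_A$ for the $k$-vector space of invariant $1$-forms on an abelian variety $A$ over $k$. Our goal is the following.

\begin{proposition}
\label{cartier}
Consider a family of dimension $d$ and $a$-number $a$. Assume that $J[p^\infty]$ has a quotient $G$ over $K$ of height $t$ and dimension $u\geq ac+2$. Then
$$d\leq u(t-u)+\frac{2(g-1)}{u-ac-1}-2 .$$
\end{proposition}

\subsection{Points of a constant abelian variety}
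\label{constant}

\begin{lemma}
\label{freeze}
After enlarging the constants by transcendence degree at most $u(t-u)$, there exist a $p$-divisible group $G_0$ over $k$ of height $t$ and dimension $u$, an abelian variety $A$ over $k$ with $A[p^\infty]=G_0\times G_0^\vee$, and an epimorphism $f:J[p^N]\to G_0[p^N]_K$.
\end{lemma}

\begin{proof}
The truncated Barsotti--Tate groups of level $N$, height $t$ and dimension $u$ form a smooth algebraic stack of finite type over $k$. At each $k$-point, the space of first order deformations has dimension $u(t-u)$; see \cite[\S4]{il} and \cite[\S1]{we}. Slicing a smooth atlas, we see that this stack is covered by smooth morphisms from varieties of dimension $u(t-u)$.

As $K$ is separably closed, $G[p^N]$ comes from a $K$-point of one of these varieties. So it is defined over a subfield of transcendence degree at most $u(t-u)$ over $k$. We take the algebraic closure of that subfield as the new field $k$.

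Over $k$, a truncated Barsotti--Tate group is the truncation of a $p$-divisible group $G_0$ \cite{il}. Every symmetric Newton polygon is that of an abelian variety \cite{ta}. Dividing such a variety by a suitable finite subgroup scheme, we obtain $A$.
\end{proof}

From now on we assume given $G_0$, $A$ and $f$ as in the lemma. Let $E$ be the quotient of $J\times A_K$ by the graph of $-f$. Multiplication by $p^N$ on each factor induces homomorphisms
$$\pi_J:E\to J,\qquad\pi_A:E\to A_K.$$
The kernel of $\pi_J$ is $A_K$, so $\pi_J$ is smooth, and $\pi_A$ restricts to $p^N$ on this kernel. Hence the differential of $\pi_A$ factors through $\Lie J$. The kernel of $\pi_A$ is $(J/\ker f)\times G_0^\vee[p^N]$, whose Lie algebra has dimension $g+t-u$. As $\dim E=g+t$, the differential of $\pi_A$ has rank $u$.

Embed $C$ in $J$ by means of a Weierstrass point, so that $\iota$ is induced by $-1$. Let $F^s$ be a separable closure of $F$. We define $S\subset A(F^s)$ as the image under $\pi_A$ of the set of points of $E(F^s)$ above the generic point of $C$. The following properties are immediate from the preceding paragraph.
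\begin{itemize}
\item[(a)] Any two elements of $S$ differ by an element of $p^NA(F^s)$.
\item[(b)] The set $S$ is stable under ${\rm Gal}(F^s/F)$, and under $\varphi\mapsto-\iota\varphi$ for any extension of $\iota$ to $F^s$.
\item[(c)] For each closed point of $C$, some $\varphi\in S$ is defined over the function field of an \'etale neighbourhood of that point.
\item[(d)] For $\eta\in\Omega_A$ and $\varphi\in S$, the pullback of $\eta$ by $\varphi$, as a differential relative to $K$, is an element $\overline\eta\in\omega$ that does not depend on $\varphi$. The forms $\overline\eta$ span a space of dimension $u$ over $K$.
\end{itemize}

Let $W_i\subset\omega$ be the $K$-span of the $\overline\eta$ for $\eta\in\Car^i\Omega_A$. The Cartier operator commutes with pullback, so $W_{i+1}\otimes\Kb=\Car(W_i\otimes\Kb)$. Consequently
\begin{equation}
\label{dimW}
W_{i+1}\subset W_i,\qquad\dim W_i\geq u-ai.
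\end{equation}
In particular $\dim W_i\geq2$ for $i\leq c$.

\subsection{The tower of subfields}
\label{tower}

In this subsection we assume that $K$ is a separable closure of $k(\tau)$, with $\tau$ transcendental. A \emph{descent of level $j$} is an $\iota$-stable subfield $F_j\subset F$ containing $K_j:=K^{p^j}$, such that
$$F=\bigoplus_{0\leq i<p^j}F_j\,\tau^i.$$
Then $F=F_j\otimes_{K_j}K$ and $F^{p^j}\subset F_j$. Let $\Gamma_j$ be the regular projective curve over $K_j$ with function field $F_j$. The map $C\to\Gamma_j$ is a universal homeomorphism, and $C_{\Kb}$ is the normalization of $\Gamma_j\otimes\Kb$.

For a local ring $R$ of $\Gamma_j$, the module $\Omega^1_{R/k}$ is free of rank $2$, because $R$ is regular and $k$ is perfect. An element of $\Omega^i_{F_j/k}$ is called \emph{regular} if it lies in $\Omega^i_{R/k}$ for all such $R$.

For $j=0$, regular $\iota$-invariant $2$-forms vanish. For $j>0$ we have the following weaker statement.

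\begin{lemma}
\label{twoforms}
If $\beta\in\Omega^2_{F_j/k}$ is regular and $\iota$-invariant, then $\Car^j\beta=0$.
\end{lemma}

\begin{proof}
Set $q=p^j$ and $z=\tau^q\in K_j$. Write $\beta=\alpha\wedge dz$ with $\alpha\in\Omega^1_{F_j/K_j}$. By adjunction, the regularity of $\beta$ means that $\alpha$ is a global section of the dualizing sheaf of $\Gamma_j/K_j$. This property is preserved by extension of scalars. By Rosenlicht's description of the dualizing sheaf \cite[Ch.~IV]{se}, we get ${\rm Res}_P(h\alpha)=0$ for every point $P$ of $C_{\Kb}$ and every $h$ in the corresponding local ring of $\Gamma_j\otimes\Kb$.

That ring contains $h^q$ for every $h\in\OO_{C_{\Kb},P}$. Therefore
$${\rm Res}_P(h\,\Car^j\alpha)^q={\rm Res}_P(h^q\alpha)=0,$$
where $\Car$ now denotes the Cartier operator of $C_{\Kb}$. So $\Car^j\alpha$ is holomorphic. It is also $\iota$-invariant, hence zero.

Choose $w$ such that $(w,z)$ is a $p$-basis of $F_j$, and expand
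$$\alpha=\sum_{0\leq i,l<q}\gamma_{i,l}^{\,q}\,w^iz^l\,dw,\qquad\gamma_{i,l}\in F_j.$$
On $C_{\Kb}$ we have $z^l=(\tau^l)^q$, and thus $0=\Car^j\alpha=\sum_l\gamma_{q-1,l}\,\tau^l\,dw$. The $\tau^l$ are linearly independent over $F_j$, so all the $\gamma_{q-1,l}$ vanish. In particular $\Car^j\beta=\gamma_{q-1,q-1}\,dw\wedge dz=0$.
\end{proof}

We write $F_j^s$ for the separable closure of $F_j$ in $F^s$.

\begin{proposition}
\label{descent}
For $0\leq j\leq b$ there exist a descent $F_j$ of level $j$ and an isogeny $h_j:A\to A_j$ over $k$ such that
$$h_j^*\Omega_{A_j}=\Car^{c_j}\Omega_A\qquad\text{and}\qquad h_j(S)\subset A_j(F_j^s).$$
Moreover, for $\eta\in\Car^{c_j}\Omega_A$, the form $\overline\eta$ lies in $\Omega^1_{F_j/K_j}\subset\Omega^1_{F/K}$.
\end{proposition}

\begin{proof}
For $j=0$ we take $F_0=F$ and $A_0=A$. Assume that $F_j$ and $h_j$ have been constructed. For $\eta\in\Omega_{A_j}$ and $\varphi\in S$, consider the absolute differential
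$$\eta^\sharp:=(h_j\varphi)^*\eta\in\Omega^1_{F_j^s/k}.$$

Multiplication by $p^N$ factors through the $N$-th power of Frobenius. Since $N\geq j+1$, the points of $p^NA_j(F^s)$ have their coordinates in $(F^s)^{p^N}\subset(F_j^s)^p$. By (a), the form $\eta^\sharp$ is therefore independent of $\varphi$. By (b), it lies in $\Omega^1_{F_j/k}$ and is anti-invariant under $\iota$. This proves the last assertion for $j$.

The form $\eta^\sharp$ is also regular. Indeed, the \'etale neighbourhoods on $C$ are pulled back from $\Gamma_j$. By (c), for each closed point of $\Gamma_j$, some $h_j\varphi$ is defined over the function field of an \'etale neighbourhood of that point. It extends to this neighbourhood because $A_j$ is proper.

Now suppose $j<b$. Invariant forms are closed, and the Cartier operator is multiplicative. Hence Lemma \ref{twoforms} gives, for $\eta_1,\eta_2\in\Omega_{A_j}$,
$$(\Car^j\eta_1)^\sharp\wedge(\Car^j\eta_2)^\sharp=\Car^j(\eta_1^\sharp\wedge\eta_2^\sharp)=0.$$
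So the elements of $V:=(\Car^j\Omega_{A_j})^\sharp$ are proportional over $F_j$. As $c_j+j=c_{j+1}$, their images in $\Omega^1_{F/K}$ span $W_{c_{j+1}}\neq0$. Thus $V$ spans a line in $\Omega^1_{F_j/k}$ that does not contain $dz$, where $z=\tau^{p^j}$.

Let $\partial$ be the unique derivation of $F_j$ that is annihilated by $V$ and satisfies $\partial z=1$. It commutes with $\iota$. For $v\in V$ we have $\Car v\in V$, and Cartier's formula
$$v(\partial^p)=\bigl((\Car v)(\partial)\bigr)^p+\partial^{p-1}\bigl(v(\partial)\bigr)$$
shows that $v(\partial^p)=0$. Since also $\partial^pz=0$, we get $\partial^p=0$. Therefore $F_{j+1}:=\ker\partial$ satisfies $F_j=\bigoplus_{i<p}F_{j+1}z^i$, and it is a descent of level $j+1$. The kernel of the extension of $\partial$ to $F_j^s$ is $F_{j+1}^s$.

The space $\Car^j\Omega_{A_j}$ is stable under $\Car$, so its annihilator in $\Lie A_j$ is stable under the $p$-th power operation. Let $A_{j+1}$ be the quotient of $A_j$ by the corresponding subgroup scheme of height one, and $h_{j+1}:A\to A_{j+1}$ the composite isogeny. The pullback of $\Omega_{A_{j+1}}$ to $A_j$ is exactly $\Car^j\Omega_{A_j}$, whence $h_{j+1}^*\Omega_{A_{j+1}}=\Car^{c_{j+1}}\Omega_A$.

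Finally, for $\varphi\in S$, the pullback by $h_{j+1}\varphi$ of any invariant form lies in $V$. The invariant forms generate the cotangent bundle, so $\partial$ kills the coordinates of $h_{j+1}\varphi$. Thus $h_{j+1}\varphi\in A_{j+1}(F_{j+1}^s)$.
\end{proof}

\subsection{A quotient curve that does not move}

We return to a family of arbitrary dimension, equipped with the data of subsection \ref{constant}. Choose a basis $v_0,\ldots,v_m$ of $W_{c_b}$ consisting of forms $\overline\eta$ with $\eta\in\Car^{c_b}\Omega_A$, and put $\rho_i=v_i/v_0\in K(x)$. By (\ref{dimW}),
\begin{equation}
\label{m}
m\geq u-ac-1\geq1 .
\end{equation}

\begin{lemma}
One of the differentials $d\rho_i\in\Omega^1_{F/K}$ is nonzero.
\end{lemma}

\begin{proof}
We work over $\Kb$. Let $e$ be the largest integer such that all the $\rho_i$ are $p^e$-th powers, say $\rho_i=\sigma_i^{p^e}$, and suppose $e\geq1$. Then $\Car v_i=\sigma_i^{p^{e-1}}\Car v_0$, and $\Car v_0\neq0$ because $W_{c_b+1}\neq0$. So $\sigma_i^{p^{e-1}}$ is a ratio of two elements of $W_{c_b}\otimes\Kb$, hence a $p^e$-th power. Thus every $\sigma_i$ is a $p$-th power, which contradicts the choice of $e$.
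\end{proof}

Let $\rho$ be one of the $\rho_i$ with $d\rho\neq0$, and set
$$y':=d\rho/v_0,\qquad F':=K(\rho_1,\ldots,\rho_m,y').$$
Let $C'$ be the regular projective curve with function field $F'$. It is smooth, since it is covered by $C$. The function $y'$ is nonzero and anti-invariant, so $\iota$ acts nontrivially on $C'$. The map $C\to C'$ is separable, and it induces a separable map
$$\psi:\PP^1=C/\iota\longrightarrow C'/\iota\simeq\PP^1.$$
The morphism $(v_0:\cdots:v_m):\PP^1\to\PP^m$ has degree at most $g-1$ and factors through $\psi$. Its image spans $\PP^m$, and so has degree at least $m$. Therefore
\begin{equation}
\label{degpsi}
\deg\psi\leq\frac{g-1}m .
\end{equation}

For $\delta\in\Der_k(K)$, let $\td$ be the unique extension of $\delta$ to $F$ with $\td\rho=0$. It is a lift, and it depends linearly on $\delta$.

\begin{lemma}
\label{rigid}
The derivation $\td$ preserves $F'$ and all the local rings of $C'$.
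\end{lemma}

\begin{proof}
By linearity, we may assume that $\delta=\partial/\partial\tau$, where $\tau,\tau_2,\ldots,\tau_d$ is a separating transcendence basis of $K/k$. The assertion can be checked after an extension of scalars. We replace $k$ by the algebraic closure of $k(\tau_2,\ldots,\tau_d)$, and then $K$ by the separable closure of $k(\tau)$. Proposition \ref{descent} now gives a descent $F_b$ with $v_i\in\Omega^1_{F_b/K_b}$ for all $i$. Hence $F_b$ contains the $\rho_i$ and $y'$.

Set $q=p^{b-1}$, and define $F_b$-linear operators $D_1$ and $D_q$ on $F$ by $D_n\tau^i=\binom in\tau^{i-n}$. By Lucas' theorem this formula is consistent for all $i\geq0$. The operator $D_1$ is a derivation that extends $\delta$ and kills $\rho$, so $D_1=\td$. In particular $\td$ kills the generators of $F'$ over $K$, and preserves $F'$. Since $\binom{iq}q\equiv i$ modulo $p$, we have
\begin{equation}
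\label{hasse}
D_q(\zeta^q)=(\td\zeta)^q\qquad\text{for all }\zeta\in F.
\end{equation}

The extension $F'/K(\rho)$ is separable. So $F'=K(\rho,w)$ for some $k$-linear combination $w$ of $y'$ and the $\rho_i$. On $C$, the poles of $\rho$ and $w$ are bounded by three times the divisor of $v_0$. Thus $(1:\rho:w)$ maps $C'$ birationally onto a plane curve of degree $e\leq6g-6$. This curve has an equation with coefficients in $K_b$, because $F_b$ and $K$ are linearly disjoint over $K_b$.

Let $P$ be a closed point of $C'$. Choose one of the three standard affine charts containing its image, with coordinates $X,Y\in F_b$, and let $\Phi\in K_b[X,Y]$ be the equation in this chart. One of the partial derivatives of $\Phi$ gives a nonzero element $h\in F_b\cap F'$. By B\'ezout's theorem,
$$\ord_Ph\leq e(e-1)<36g^2\leq q.$$

Let $R$ be the integral closure in $F'$ of the coordinate ring $K[X,Y]\subset F'$. The partial derivatives of the equation of a plane curve lie in its conductor, so $hR\subset K[X,Y]$. The operator $D_q$ preserves $K[X,Y]=\bigoplus_{i<p^b}K_b[X,Y]\tau^i$. For $\zeta\in R$, formula (\ref{hasse}) therefore gives
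$$h\,(\td\zeta)^q=D_q(h\zeta^q)\in K[X,Y].$$
Hence $q\ord_P(\td\zeta)\geq-\ord_Ph>-q$, and $\td\zeta$ is regular at $P$. As $\OO_{C',P}$ is a localization of $R$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cartier}]
By Lemma \ref{freeze}, it is enough to show that a family equipped with the data of subsection \ref{constant} has dimension at most $2(g-1)/(u-ac-1)-2$.

Let $\sum r_s\,s$ be the different of $\psi$; it has degree $2\deg\psi-2$. We claim that $m_s(\td)\leq r_s$ for every $s$ and every $\delta$. Changing coordinates if necessary, we may assume $s\neq\infty$. Choose a coordinate $x'$ on $C'/\iota$ that is finite at $\psi(s)$, so that $r_s=v_s(dx'/dx)$. With $\td=\delta_s+\eta\,d/dx$, we have
\begin{equation}
\label{last}
\eta\,\frac{dx'}{dx}=\td x'-\delta_sx'.
\end{equation}
By Lemma \ref{rigid}, the right side is regular at $s$. This proves the claim when $s$ is not a branch point.

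If $s$ is a branch point, then $\psi(s)$ is a rational branch point of $C'\to C'/\iota$, because $F$ is the compositum of $F'$ and $K(x)$. We may then take $x'$ to vanish at $\psi(s)$. As $\td$ is regular on $C'$ and commutes with $\iota$, the function $\td x'$ vanishes at $\psi(s)$. Likewise $\delta_sx'$ vanishes at $s$. So (\ref{last}) gives $v_s(\eta)\geq1-r_s$, which is the claim by (\ref{poles}).

By Lemma \ref{count}, the dimension of the family is at most $2\deg\psi-2$. We conclude with (\ref{m}) and (\ref{degpsi}).
\end{proof}

\section{Consequences for the Newton strata}
\label{sec4}

We apply the preceding results to the family given by the generic curve of $T$.

\subsection{Proof of Theorem \ref{main1} and Corollary \ref{cor1}}

Take $H'$ as in Lemma \ref{horizontal}. Then $u=\dim(H'\cap\omega)\geq\nu(t)>n\lceil g/p\rceil$, and Proposition \ref{wronskian} with $r=n+1$ gives the theorem.

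For the corollary, note that $\lambda\leq\frac12$, and set $\mu=\lceil g/p\rceil(1-\lambda)/\lambda$. If $9\mu\geq g$, then $6\sqrt{\mu g}\geq2g$ and there is nothing to prove. Otherwise put
$$n=\left\lceil\sqrt{g/\mu}\,\right\rceil\leq\frac43\sqrt{g/\mu},\qquad t=\left\lfloor\frac{n\lceil g/p\rceil}\lambda\right\rfloor+1.$$
We have $t\leq2n\mu+1\leq2g$ and $\nu(t)\geq\lambda t>n\lceil g/p\rceil$. Moreover $t-\nu(t)\leq(1-\lambda)t\leq n\mu+1$. Theorem \ref{main1} yields
$$\dim T\leq2n\mu+\frac{2g}n\leq\frac{14}3\sqrt{\mu g}.$$
The statement on the supersingular locus is the case $\lambda=\frac12$. \qed

\subsection{Proof of Theorem \ref{main2} and Corollary \ref{cor2}}

The theorem follows from Lemma \ref{quotient} and Proposition \ref{cartier}.

For the corollary, set $u_0=ac+1+\lceil g^{1/3}\rceil$. We show that
$$\dim T\leq\frac{(u_0+h)^2}\lambda+2g^{2/3}.$$
If $u_0>g$, the right side exceeds $2g$. Otherwise, since the ordinates of consecutive integral points of the polygon differ by at most $h$, there is an integral point $(t,u)$ with $u_0\leq u\leq u_0+h$. We have $t\leq u/\lambda$ and $u-ac-1\geq g^{1/3}$, so Theorem \ref{main2} gives the inequality. As $c=O(\log^2g)$ uniformly in $p$, this proves the general statement. The supersingular case is $\lambda=\frac12$, $h=2$. \qed

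\end{document}
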